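\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}

\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Assumption}[Theorem]{Assumption}
\newtheorem{Lemma}[Theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{Remark}[Theorem]{Remark}
\newtheorem{Example}[Theorem]{Example}

\def\E{\mathbb{E}}
\def\P{\mathbb{P}}
\def\R{\mathbb{R}}
\def\C{\mathbb{C}}
\def\Z{\mathbb{Z}}
\def\D{\mathbb{D}}
\def\I{\mathbb{I}}
\def\Ac{\mathcal{A}}
\def\Cc{\mathcal{C}}
\def\Dc{\mathcal{D}}
\def\Kc{\mathcal{K}}
\def\Mc{\mathcal{M}}
\def\Wc{\mathcal{W}}
\def\MP{\mathrm{MP}}
\def\eps{\varepsilon}
\def\Psih{\widehat{\Psi}}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}

\title{Uniqueness in law for superprocesses\\ with state-dependent branching rate}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that the martingale problem of a Dawson--Watanabe superprocess remains well-posed when the branching rate $\gamma(X_t,x)$ depends on the current population $X_t$. The spatial motion is an arbitrary Feller process. The rate is bounded and positive, and is locally an absolutely convergent sum of H\"older functions of boundedly many linear statistics of $X_t$. Neither the H\"older exponent nor the strength of the interaction is restricted. As an application, we obtain well-posedness in every dimension for super-Brownian motion branching at rate $g(h*X_t(x))$, with $h$ a smooth kernel and $g$ H\"older continuous. The proof adapts the regime-switching representation of Henry-Labord\`ere, Tan and Touzi \cite{HTT}. The rate is frozen and the error is corrected at exponential times, by weights which come here from Cauchy's formula in a complex branching time.

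\vspace{3mm}
\noindent{\bf MSC2020.} Primary 60J68; secondary 60J35, 60H15.

\vspace{3mm}
\noindent{\bf Key words.} Superprocess, interactive branching, martingale problem, regime switching, automatic differentiation.
\end{abstract}

\section{Introduction}

Let $E$ be a compact metric space, and let $A$, with domain $D(A)$, generate a conservative Feller semigroup $(P_t)_{t\ge0}$ on $C(E)$. Let $\Mc$ be the space of finite Borel measures on $E$, with the weak topology. We write $\mu(f):=\int f\,d\mu$, and $\|f\|$ for the supremum norm. Given a bounded Borel function $\gamma:\Mc\times E\to[0,\infty)$, a continuous $\Mc$-valued process $X$ is said to solve $\MP(\gamma)$ if, for all $f\in D(A)$,
\begin{equation}\label{eq:MP}
\begin{split}
&Z_t(f):=X_t(f)-X_0(f)-\int_0^tX_s(Af)\,ds\quad\text{is a local martingale,}\\
&\text{and}\quad\langle Z(f)\rangle_t=\int_0^t\!\int_E\gamma(X_s,x)f(x)^2\,X_s(dx)\,ds.
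\end{split}
\end{equation}
Such a process describes a large population whose members move according to $A$ and branch at rate $\gamma(X_t,x)$. Motions in $\R^d$ are included by adding a trap at infinity. We ask whether $\MP(\gamma)$ is \emph{well-posed}, that is, whether each initial law gives rise to exactly one law for $X$. When $\gamma(\mu,x)=\gamma_0(x)$, the answer comes from the classical formula $\E[e^{-X_t(\psi)}]=\E[e^{-X_0(V_t\psi)}]$, where $\psi_t=V_t\psi$ solves
\begin{equation}\label{eq:logLaplace}
\psi_t=P_t\psi-\frac12\int_0^tP_{t-s}\big(\gamma_0\psi_s^2\big)\,ds .
\end{equation}
This formula expresses the independence of distinct families, which is lost as soon as $\gamma$ depends on $\mu$.

Two other kinds of interaction are well understood. A state-dependent growth rate is removed by the Girsanov transformation of Dawson \cite{Dawson}. A state-dependent motion is treated by the historical calculus of Perkins \cite{Perkins95}, or by the particle representation of Donnelly and Kurtz \cite{DK}. For a state-dependent branching rate, solutions were constructed by M\'el\'eard and Roelly \cite{MR} and by Delmas and Dhersin \cite{DD}. Their uniqueness is a long-standing problem, discussed in Perkins \cite[Chapter V]{Perkins02} and in the introduction of \cite{ABBP}. The difficulty is that the noise in \eqref{eq:MP} is both infinite-dimensional and degenerate.

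The available answers are of three types. For the related Fleming--Viot model, Dawson and March \cite{DM} proved uniqueness when the sampling rate is close to a constant, in a norm which is too strong for localization. For finite $E$, uniqueness was proved by Athreya, Barlow, Bass and Perkins \cite{ABBP} for continuous coefficients, and by Bass and Perkins \cite{BP03} under other boundary assumptions for H\"older coefficients; see \cite{BP04} for countable $E$. Finally, in dimension one the population has a density which solves a stochastic heat equation. Special interactions through this density were treated by Mytnik \cite{Mytnik}, Athreya and Tribe \cite{AT}, and Ji, Xiong and Yang \cite{JXY}.

More recently, Han \cite{Han} proved uniqueness in law for the stochastic heat equation with a uniformly non-degenerate noise coefficient of any H\"older order. This does not apply to \eqref{eq:MP}, where the noise vanishes outside the support of $X$, and where there is no density if $d\ge2$. To our knowledge, uniqueness was not known for the basic model of super-Brownian motion with
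\begin{equation}\label{eq:local}
\gamma(\mu,x)=g\big(h*\mu(x)\big),
\end{equation}
even for smooth $g$ and $h$.

In this paper we prove well-posedness for every Feller motion and every bounded positive rate which is locally of the form
\[
\gamma(\mu,x)=\sum_{j\ge1}g_j\big(x,\mu(h^j_1),\dots,\mu(h^j_m)\big),
\]
where the H\"older norms of the $g_j$, of some order $\alpha>0$, are summable. We deduce well-posedness for \eqref{eq:local} in every dimension, for any H\"older function $g$ which is bounded above and away from zero, any Schwartz kernel $h$, and any initial measure with finite moments. No smallness of the interaction is required.

Our starting point is the method designed by Henry-Labord\`ere, Tan and Touzi \cite{HTT} for the unbiased simulation of SDEs, which is related to the probabilistic parametrix of Bally and Kohatsu-Higa \cite{BK}. They freeze the coefficients, and view the remainder of the generator as a source term which is sampled at exponential times. An automatic differentiation weight then turns the derivatives in this term into values of the function itself, so that the procedure can be repeated. In our case, the remainder acts on $e^{-\mu(\psi)}$ through terms $\mu(\phi\psi^2)e^{-\mu(\psi)}$, and the Gaussian weights of \cite{HTT} are not available. We use instead the identity
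\begin{equation}\label{eq:Cauchy}
\mu(\phi\psi^2)\,e^{-\mu(\psi)}
=\frac1{2\pi i}\oint\exp\Big\{-\mu\Big(\frac{\psi}{1+w\phi\psi}\Big)\Big\}\frac{dw}{w^2}.
\end{equation}
The integrand is the Laplace functional of a motionless population which has branched during the complex time $2w\phi(x)$. The exponents must therefore be complex. We keep them in discs tangent to the imaginary axis. The flow \eqref{eq:logLaplace} shrinks these discs fast enough to pay for the weights, whatever the space $E$ and the motion $A$.

A second argument is needed to reach all H\"older exponents. For $w\ge0$, the operation in \eqref{eq:Cauchy} is a Markov kernel and costs nothing. Interpolating between real and complex $w$ replaces the polynomial cost of a Fourier expansion by an arbitrarily small power of it. This step is in the spirit of Stein's interpolation of analytic families \cite{Stein}. We also note that dual processes with jumps or signs appear in \cite{DM,Mytnik,AT}, that complex time is a known tool for square-root diffusions in finite dimension \cite{EM}, and that the final localization is that of Stroock and Varadhan \cite{SV}.

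Section \ref{sec:small} gives a representation formula for rates which are close to a frozen one. General rates are treated in Section \ref{sec:general}, and examples, including \eqref{eq:local}, in Section \ref{sec:examples}. The remaining proofs are in Section \ref{sec:proofs}, which begins with a simple case showing the mechanism. The Appendix contains the standard facts on martingale problems that we use, and a decomposition of H\"older functions.

\section{Superprocesses with almost frozen branching rate}\label{sec:small}

\subsection{Exponential sums and switches}

For $\Lambda>0$, consider the closed disc with diameter $[0,\Lambda]$, and the continuous functions with values in it:
\[
\D_\Lambda:=\{z\in\C:\ |z|^2\le\Lambda\re z\},\qquad \Dc_\Lambda:=C(E;\D_\Lambda).
\]
These sets are convex and increase with $\Lambda$. Moreover,
\begin{equation}\label{eq:discs}
\D_\Lambda+\D_{\Lambda'}=\D_{\Lambda+\Lambda'},
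\qquad
\D_\Lambda\setminus\{0\}=\{z\ne0:\ \re(1/z)\ge1/\Lambda\}.
\end{equation}
We set $e_\psi(\mu):=e^{-\mu(\psi)}$, so that $|e_\psi|\le1$ for $\psi\in\Dc_\Lambda$. An \emph{exponential sum of type $(\Lambda,M)$} is a finite sum
\[
F=\sum_lc_l\,e_{\psi_l},\qquad\text{with}\quad\psi_l\in\Dc_\Lambda,\quad c_l\in\C,\quad\sum_l|c_l|\le M.
\]
Such a sum is always given together with its terms, and the operations below act term by term.

A \emph{switch of complexity $K\ge1$} is a finite sum
\[
b(\mu,x)=\sum_yp_y(\mu)\,\phi_y(x),
\]
with the following properties:
\begin{itemize}
\item $\phi_y\in C(E;[0,1])$, $p_y\ge0$, and $\sum_yp_y\le1$ on $\Mc$;
\item each $p_y$ is an exponential sum of type $(K,M_y)$, with $\sum_yM_y\le K$.
\end{itemize}
One may think of a noisy measurement of the population, which selects the regime $\phi_y$ with probability $p_y(\mu)$.

\begin{Assumption}\label{ass:small}
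We have $\gamma=\gamma_0+\sum_{j\ge1}\eps_jb_j$, where $\gamma_0\in C(E)$ satisfies $c:=\min\gamma_0>0$, the $\eps_j$ are real numbers, and $b_j=\sum_yp_{j,y}\phi_{j,y}$ is a switch of complexity $K_j$. For some $\theta\in(0,1]$,
\[
\kappa:=\frac{64}{c\,\theta^3}\sum_{j\ge1}|\eps_j|K_j^{2\theta}<1 .
\]
\end{Assumption}

Such a rate is bounded and continuous. It is also positive, because $\bar\eps:=\sum_j|\eps_j|<c$. We may suppose that $\bar\eps>0$, by adding a null switch if necessary.

\subsection{The regime-switching representation}

Set
\[
T:=\frac2c,\qquad \ell_s(\Lambda):=\frac{\Lambda}{1+c\Lambda s/2}.
\]
For $F=\sum_lc_le_{\psi_l}$ of type $(\Lambda,M)$, $s\ge0$, and $w\in\C$ with $|w|\le1/(2\Lambda)$, define
\[
Q_sF:=\sum_lc_l\,e_{V_s\psi_l},
\qquad
S^j_wF:=\sum_yp_{j,y}\sum_lc_l\,e_{\psi_l/(1+w\phi_{j,y}\psi_l)} .
\]
Lemma \ref{lem:flow} below shows that $Q_sF$ is well defined and of type $(\ell_s(\Lambda),M)$. The map $\psi\mapsto\psi/(1+w\phi\psi)$ adds $w\phi$ to $1/\psi$. By \eqref{eq:discs}, it sends $\Dc_\Lambda$ into $\Dc_{2\Lambda}$ when $\|\phi\|\le1$. After expanding the $p_{j,y}$, we see that $S^j_wF$ is of type $(2\Lambda+K_j,MK_j)$.

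Let $(\tau_k,J_k,U_k)_{k\ge1}$ be independent random variables. Each $\tau_k$ is exponential with mean one, $\P[J_k=j]=|\eps_j|/\bar\eps$, and $U_k$ is uniform on $[0,2\pi]$. Put $T_0:=0$, $T_k:=\tau_1+\dots+\tau_k$ and $N_t:=\max\{k:T_k\le t\}$.

Fix a non-negative $f\in C(E)$, and start from $F_0:=e_f$, $\Lambda_0:=1\vee\|f\|$ and $M_0:=1$. For $k\ge1$, define
\begin{equation}\label{eq:scheme}
\begin{gathered}
\Lambda_k^-:=\ell_{\tau_k}(\Lambda_{k-1}),\qquad
w_k:=\frac{\theta^2e^{iU_k}}{16\Lambda_k^-},\qquad
F_k:=S^{J_k}_{w_k}Q_{\tau_k}F_{k-1},\\
\Lambda_k:=2\Lambda_k^-+K_{J_k},\qquad M_k:=M_{k-1}K_{J_k}.
\end{gathered}
\end{equation}
Then $F_k$ is of type $(\Lambda_k,M_k)$, and $\Lambda_k\ge1$. For $t\in[0,T]$ and a probability measure $\nu$ on $\Mc$, we introduce
\begin{equation}\label{eq:Psi}
\Psih:=e^t\,\nu\big(Q_{t-T_{N_t}}F_{N_t}\big)\prod_{k=1}^{N_t}\Wc_k,
\qquad\text{with}\quad
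\Wc_k:=\frac{\bar\eps\,\mathrm{sgn}(\eps_{J_k})}{2w_k}.
\end{equation}

\begin{Theorem}\label{thm:small}
Under Assumption \ref{ass:small}, we have $\E|\Psih|\le\Lambda_0^\theta/(1-\kappa)$, and every solution $X$ of $\MP(\gamma)$ with initial law $\nu$ satisfies
\[
\E\big[e^{-X_t(f)}\big]=\E\big[\Psih\big],\qquad t\in[0,T].
\]
In particular, $\MP(\gamma)$ is well-posed.
\end{Theorem}

The obvious bound on $F_k$ is $M_k$. The next lemma, proved in Section \ref{sec:proof_small}, shows that its terms largely cancel.

\begin{Lemma}\label{lem:interp}
For all values of $(\tau_k,J_k,U_k)_{k\ge1}$, all $n\ge0$ and all $s\ge0$, we have $\sup_{\Mc}|Q_sF_n|\le M_n^\theta$.
\end{Lemma}

\begin{proof}[Proof of Theorem \ref{thm:small}]
(i) We begin with the integrability. Let $\Lambda,K\ge1$, and write $\ell_s=\ell_s(\Lambda)$. Since $\frac d{ds}\ell_s=-\frac c2\ell_s^2$,
\[
\int_0^T\ell_s^{1+\theta}ds\le\frac{2\Lambda^\theta}{c\theta},
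\qquad
\int_0^T\ell_s\,ds=\frac2c\log(1+\Lambda)\le\frac{4\Lambda^\theta}{c\theta}.
\]
As $(2\ell_s+K)^\theta\le2\ell_s^\theta+K^\theta$, it follows that
\begin{equation}\label{eq:key}
\int_0^T\ell_s\,(2\ell_s+K)^\theta\,ds\le\frac8{c\theta}(\Lambda K)^\theta .
\end{equation}
Let $\I_n[\,\cdot\,]$ denote the expectation in $(J_k,U_k)_{k\le n}$, followed by the Lebesgue integral in $(\tau_1,\dots,\tau_n)\in(0,\infty)^n$ over $\{T_n<t\}$. For $n=0$, this is the identity. The distribution of the Poisson arrival times gives
\begin{equation}\label{eq:terms}
\E\big[\Psih\,{\bf1}_{\{N_t=n\}}\big]=\I_n\Big[\nu\big(Q_{t-T_n}F_n\big)\prod_{k=1}^n\Wc_k\Big],
\end{equation}
and likewise with absolute values. Set
\[
a_n:=\I_n\Big[(\Lambda_nM_n)^\theta\prod_{k=1}^n|\Wc_k|\Big].
\]
We have $|\Wc_n|=8\bar\eps\Lambda_n^-/\theta^2$. Integrating first in $(\tau_n,J_n,U_n)$ and using \eqref{eq:key}, we get
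\[
a_n\le\frac8{\theta^2}\sum_j|\eps_j|\,K_j^\theta\,\frac{8K_j^\theta}{c\theta}\;a_{n-1}=\kappa\,a_{n-1}.
\]
Hence
\begin{equation}\label{eq:an}
a_n\le\kappa^n\Lambda_0^\theta .
\end{equation}
By Lemma \ref{lem:interp}, $\E|\Psih|\le\sum_na_n\le\Lambda_0^\theta/(1-\kappa)$.

(ii) The representation and the well-posedness are proved in Section \ref{sec:proof_small}.
\end{proof}

\section{Superprocesses with general branching rate}\label{sec:general}

For $\alpha\in(0,1]$ and a continuous function $g:E\times\R^m\to\R$, let
\[
[g]_\alpha:=\sup_{x,\,v\ne v'}\frac{|g(x,v)-g(x,v')|}{|v-v'|^\alpha},
\qquad
\|g\|_\alpha:=\|g\|+[g]_\alpha .
\]
Only continuity is required in $x$. Bounding an increment by the geometric mean of its two obvious bounds gives
\begin{equation}\label{eq:Holder}
\|g\|_{\alpha/2}\le\|g\|+\big(2\|g\|\,[g]_\alpha\big)^{1/2}.
\end{equation}
We say that $h=(h_1,\dots,h_m)\in C(E)^m$ is \emph{normalized} if $\|h_k\|\le1$ for all $k$. We write $\mu(h):=(\mu(h_1),\dots,\mu(h_m))$.

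\begin{Assumption}\label{ass:general}
The function $\gamma$ is bounded and strictly positive. Every point of $\Mc$ has an open neighbourhood $O$ such that
\begin{equation}\label{eq:series}
\gamma(\mu,x)=\sum_{j\ge1}g_j\big(x,\mu(h^j)\big)\ \text{ on }O\times E,
\qquad\text{with}\quad\sum_{j\ge1}\|g_j\|_\alpha<\infty .
\end{equation}
Here the $h^j\in C(E)^m$ are normalized and the $g_j$ are continuous. All these objects, as well as $m\ge1$ and $\alpha\in(0,1]$, may depend on $O$.
\end{Assumption}

\begin{Theorem}\label{thm:general}
Under Assumption \ref{ass:general}, $\MP(\gamma)$ is well-posed.
\end{Theorem}

\begin{proof}
The function $\gamma$ is continuous. By Lemma \ref{lem:MP}(iii) and Theorem \ref{thm:small}, it suffices to show that, near any $\mu_0\in\Mc$, it coincides with a rate satisfying Assumption \ref{ass:small}. Let $O$ be the neighbourhood of $\mu_0$ in \eqref{eq:series}. We freeze the rate at $\gamma_0:=\gamma(\mu_0,\cdot)$, whose minimum $c$ is positive because $E$ is compact.

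(i) For $\delta>0$, let $g_j^\delta(x,v)$ be the truncation of $g_j(x,v)-g_j(x,\mu_0(h^j))$ to $[-\delta,\delta]$. Then $[g_j^\delta]_\alpha\le\|g_j\|_\alpha$ and $\|g_j^\delta\|\le\delta\wedge2\|g_j\|_\alpha$. By \eqref{eq:Holder} and dominated convergence,
\begin{equation}\label{eq:smallnorm}
\sum_j\|g_j^\delta\|_{\alpha/2}\longrightarrow0\quad\text{as }\delta\to0 .
\end{equation}
Fix an integer $n>\mu_0(1)$, and let
\[
O_\delta:=\Big\{\mu\in O:\ \mu(1)<n,\quad\sum_j\|g_j\|_\alpha\,|\mu(h^j)-\mu_0(h^j)|^\alpha<\delta\Big\}.
\]
The last series converges locally uniformly, so $O_\delta$ is an open neighbourhood of $\mu_0$. No truncation takes place on $O_\delta$. Therefore
\[
\gamma(\mu,x)=\gamma_0(x)+\sum_jg_j^\delta\big(x,\mu(h^j)\big)\quad\text{on }O_\delta\times E.
\]

(ii) Apply Lemma \ref{lem:Fejer}, with $a=\alpha/2$, to each $g_j^\delta$. We obtain switches $b_l$ and reals $\eps_l$ such that $\gamma=\gamma_0+\sum_l\eps_lb_l$ on $O_\delta\times E$, and
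\[
\sum_l|\eps_l|K_l^{2\theta}\le C\sum_j\|g_j^\delta\|_{\alpha/2}.
\]
The constants $\theta$ and $C$ depend only on $(\alpha,m,n)$. By \eqref{eq:smallnorm}, the rate $\gamma_0+\sum_l\eps_lb_l$ satisfies Assumption \ref{ass:small} when $\delta$ is small.
\end{proof}

\begin{Remark}
The number $m$ of statistics in each term of \eqref{eq:series} must be bounded, although infinitely many statistics may occur in total. Thus we do not cover every rate which is merely Lipschitz for a Wasserstein distance. Nor do we treat rates which vanish, or motions which depend on the population. For finite $E$, the results of \cite{ABBP,BP03} allow more general drifts than \eqref{eq:MP}.
\end{Remark}

\section{Examples}\label{sec:examples}

\subsection{Interaction through finitely many statistics}

\begin{Example}
Let $h_1,\dots,h_m\in C(E)$. Let $g:E\times\R^m\to(0,\infty)$ be bounded, continuous, and locally H\"older in its second argument, uniformly in $x$. After rescaling the $h_k$ and truncating the arguments of $g$, the rate
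\[
\gamma(\mu,x)=g\big(x,\mu(h_1),\dots,\mu(h_m)\big)
\]
is locally of the form \eqref{eq:series}, with a single term. Hence $\MP(\gamma)$ is well-posed for every Feller motion. The $h_k$ need not belong to $D(A)$, and the covariance matrix of the statistics $X_t(h_k)$ may degenerate.
\end{Example}

\subsection{Super-Brownian motion regulated by its local density}

Let $d\ge1$ and $E=\R^d\cup\{\infty\}$. Let $A$ be the generator of Brownian motion on $\R^d$, with $\infty$ as a trap. Given $h:\R^d\to\R^r$, set
\[
H(\mu,x):=\int_{\R^d}h(x-y)\,\mu(dy)\quad\text{for }x\in\R^d,\qquad H(\mu,\infty):=0 .
\]

\begin{Assumption}\label{ass:local}
The components of $h$ are Schwartz functions. The function $g:E\times\R^r\to\R$ is continuous, $\inf g>0$, and $\|g\|_\alpha<\infty$ for some $\alpha\in(0,1]$.
\end{Assumption}

\begin{Theorem}\label{thm:local}
Let Assumption \ref{ass:local} hold, and let $\gamma(\mu,x):=g(x,H(\mu,x))$. Let $\mu_0$ be a finite measure on $\R^d$ with finite moments of all orders. Then $\MP(\gamma)$ has a solution with $X_0=\mu_0$, and its law is unique. This solution never charges $\infty$.
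\end{Theorem}

Each location now uses its own statistic of the population. The proof, in Section \ref{sec:proof_local}, reduces this continuum of statistics to a series \eqref{eq:series} by Taylor expansions of the kernel.

\section{Proofs}\label{sec:proofs}

\subsection{A toy example}

The following case illustrates the method and is not used later. Take $\gamma(\mu,x)=1+\eps\phi(x)e^{-\mu(1)}$, with $\|\phi\|\le1$, so that $\gamma_0=c=1$ and $T=2$. For two solutions $X$ and $X'$ with the same initial law, put
\[
\Delta(t,\Lambda):=\sup_{\psi\in\Dc_\Lambda}\big|\E[e_\psi(X_t)]-\E[e_\psi(X'_t)]\big|\le2 .
\]
Lemma \ref{lem:Duhamel} below expresses this difference through the source term $\frac\eps2\mu(\phi\psi_s^2)e^{-\mu(\psi_s+1)}$, where $\psi_s=V_s\psi\in\Dc_{\ell_s}$ and $\ell_s=\ell_s(\Lambda)$. Apply \eqref{eq:Cauchy} on the circle $|w|=1/(2\ell_s)$. The source term becomes an average of exponentials with exponents in $\Dc_{2\ell_s+1}$ and weights of modulus $|\eps|\ell_s$. Hence
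\[
\Delta(t,\Lambda)\le|\eps|\int_0^t\ell_s\,\Delta(t-s,2\ell_s+1)\,ds .
\]
By \eqref{eq:key} with $\theta=K=1$, the finite number $D:=\sup_{t\le2,\,\Lambda\ge1}\Delta(t,\Lambda)/\Lambda$ satisfies $D\le8|\eps|D$. It therefore vanishes if $|\eps|<1/8$.

For a H\"older rate, this argument would cost the whole sum of the Fourier coefficients at each step. Lemma \ref{lem:interp} removes this loss.

\subsection{The frozen process}

In this subsection, $\gamma_0\in C(E)$ only satisfies $\gamma_0\ge c\ge0$. We view $C(E;\C)$ as a complex Banach space.

\begin{Lemma}\label{lem:flow}
For $\psi\in\Dc_\Lambda$, equation \eqref{eq:logLaplace} has a unique global solution, and $V_t\psi\in\Dc_{\ell_t(\Lambda)}$. The map $V_t$ is Lipschitz on $\Dc_\Lambda$. If $\zeta\mapsto\psi(\zeta)\in\Dc_\Lambda$ is holomorphic, then so is $\zeta\mapsto V_t\psi(\zeta)$.
\end{Lemma}

\begin{proof}
The nonlinearity is locally Lipschitz. There is thus a unique maximal solution $(\psi_t)_{t<t^*}$, which is unbounded if $t^*<\infty$. Fix $t<t^*$, let $s=t/n$, and define
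\[
\psi^0:=\psi,\qquad\psi^{k+1}:=P_s\Big(\frac{\psi^k}{1+s\gamma_0\psi^k/2}\Big),\quad k<n .
\]
The inner operation increases $\re(1/\psi^k)$ by at least $cs/2$. The Markov operator $P_s$ preserves each $\Dc_{\Lambda'}$, by convexity. By \eqref{eq:discs}, we get $\psi^k\in\Dc_{\ell_{ks}(\Lambda)}$.

The $\psi^k$ are uniformly bounded, and the denominators have modulus at least one. Also $u\mapsto\gamma_0\psi_u^2$ is continuous on $[0,t]$, and $(P_u)$ is strongly continuous. Therefore, uniformly in $k<n$,
\[
\psi^{k+1}=P_s\big(\psi^k-\tfrac s2\gamma_0(\psi^k)^2\big)+O(s^2),
\qquad
\psi_{(k+1)s}=P_s\big(\psi_{ks}-\tfrac s2\gamma_0\psi_{ks}^2\big)+o(s).
\]
The discrete Gronwall lemma gives $\psi^n\to\psi_t$ as $n\to\infty$. Hence $\psi_t\in\Dc_{\ell_t(\Lambda)}$, and $t^*=\infty$.

The Lipschitz property follows from \eqref{eq:logLaplace} and Gronwall's lemma. Finally, the approximations $\psi^n(\zeta)$ are holomorphic and uniformly bounded, so their pointwise limit is holomorphic.
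\end{proof}

\begin{Lemma}\label{lem:Duhamel}
Let $\gamma\ge0$ be bounded and continuous, and let $X$ solve $\MP(\gamma)$. For $\psi\in\Dc_\Lambda$ and $\psi_s:=V_s\psi$,
\begin{equation}\label{eq:Duhamel}
\begin{split}
\E[e_\psi(X_t)]={}&\E[e_{\psi_t}(X_0)]\\
&+\frac12\int_0^t\E\Big[X_{t-s}\big((\gamma(X_{t-s},\cdot)-\gamma_0)\psi_s^2\big)\,e_{\psi_s}(X_{t-s})\Big]ds .
\end{split}
\end{equation}
\end{Lemma}

\begin{proof}
For all $\chi\in\Dc_\Lambda$ and $\mu\in\Mc$,
\begin{equation}\label{eq:bounded}
\mu(|\chi|^2)\,|e_\chi(\mu)|\le\Lambda\,\mu(\re\chi)\,e^{-\mu(\re\chi)}\le\Lambda .
\end{equation}
All the integrands in \eqref{eq:Duhamel} are thus bounded, which allows two reductions by dominated convergence. Conditioning on $\{X_0(1)\le n\}$, we may assume that $X_0(1)$ is bounded. Then $\E[\sup_{s\le t}X_s(1)]<\infty$, by \eqref{eq:MP} with $f=1$ and Doob's inequality. Replacing $\psi$ by $\delta^{-1}\int_0^\delta P_u\psi\,du\in\Dc_\Lambda$, we may also assume that $\psi$ belongs to the complexified domain of $A$.

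A mild solution with a $C^1$ nonlinearity and an initial value in the domain is classical \cite[Theorem 6.1.5]{Pazy}. So $s\mapsto\psi_s$ is $C^1$, with derivative $A\psi_s-\frac12\gamma_0\psi_s^2$. Let $\Phi(u,s):=\E[e_{\psi_s}(X_u)]$. It\^o's formula in $u$ and differentiation in $s$ give
\begin{align*}
\partial_u\Phi&=\E\big[X_u\big(-A\psi_s+\tfrac12\gamma(X_u,\cdot)\psi_s^2\big)\,e_{\psi_s}(X_u)\big],\\
\partial_s\Phi&=\E\big[X_u\big(-A\psi_s+\tfrac12\gamma_0\psi_s^2\big)\,e_{\psi_s}(X_u)\big].
\end{align*}
Both derivatives are jointly continuous. Integrating $\frac d{ds}\Phi(t-s,s)$ over $[0,t]$ yields \eqref{eq:Duhamel}.
\end{proof}

Apply \eqref{eq:Duhamel} with $\gamma=\gamma_0$, to a solution started at $\mu$, which exists by Lemma \ref{lem:MP}(i). We find that $Q_sF(\mu)=\E[F(X_s)]$ for every exponential sum $F$. Consequently,
\begin{equation}\label{eq:Qcontr}
\sup_\Mc|Q_sF|\le\sup_\Mc|F| .
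\end{equation}
Next, take $A=0$ and $\gamma_0=2w\phi$, with $w\ge0$ and $\phi\ge0$. Then $V_1\psi=\psi/(1+w\phi\psi)$. So \eqref{eq:Qcontr} also bounds each inner sum in the definition of $S^j_w$. Since $p_{j,y}\ge0$ and $\sum_yp_{j,y}\le1$, we obtain
\begin{equation}\label{eq:Scontr}
\sup_\Mc|S^j_wF|\le\sup_\Mc|F|\qquad\text{for real }w\in[0,1/(2\Lambda)].
\end{equation}

\subsection{Proof of Lemma \ref{lem:interp} and end of the proof of Theorem \ref{thm:small}}\label{sec:proof_small}

\begin{proof}[Proof of Lemma \ref{lem:interp}]
(i) Let $\eta:=\theta/2$. For each $k$, choose real numbers $u_k$ and $v_k$ such that $(u_k+i\eta v_k)^2=w_k$, and set
\[
z_k(\zeta):=(u_k+v_k\zeta)^2,\qquad|\zeta|<1 .
\]
Then $z_k(i\eta)=w_k$, and $z_k(\zeta)\ge0$ for real $\zeta$. By the Cauchy--Schwarz inequality,
\[
|z_k(\zeta)|\le(u_k^2+\eta^2v_k^2)(1+\eta^{-2})\le\frac{2|w_k|}{\eta^2}=\frac1{2\Lambda_k^-}.
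\]
We may therefore define
\[
F_0^\zeta:=F_0,\qquad F_k^\zeta:=S^{J_k}_{z_k(\zeta)}Q_{\tau_k}F_{k-1}^\zeta .
\]
By induction, $F_k^\zeta$ is of type $(\Lambda_k,M_k)$, and $F_k^{i\eta}=F_k$. Its coefficients do not depend on $\zeta$. Its exponents are holomorphic in $\zeta$, by Lemma \ref{lem:flow}.

(ii) Fix $\mu\in\Mc$, and let $G(\zeta):=Q_sF_n^\zeta(\mu)$. This function is holomorphic in the unit disc, where $|G|\le M_n$. By \eqref{eq:Qcontr} and \eqref{eq:Scontr}, we have $|G|\le1$ on $(-1,1)$.

The conformal map $\xi=\log\frac{1+\zeta}{1-\zeta}$ sends the disc onto the strip $|\im\xi|<\pi/2$. It sends $(-1,1)$ onto $\R$, and $i\eta$ to $2i\arctan\eta$. We have $2\arctan\eta\le\theta\le1$ and $M_n\ge1$. Hadamard's three-lines theorem on $0\le\im\xi\le1$ then gives
\[
|Q_sF_n(\mu)|=|G(i\eta)|\le M_n^{2\arctan\eta}\le M_n^\theta .\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:small}, part (ii)]
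Let $X$ solve $\MP(\gamma)$ with initial law $\nu$, and denote by $\nu_u$ the law of $X_u$.

(a) For $F=\sum_lc_le_{\psi_l}$ of type $(\Lambda,M)$, let
\[
G_jF(\mu):=\sum_lc_l\,\mu\big(b_j(\mu,\cdot)\psi_l^2\big)\,e_{\psi_l}(\mu).
\]
By \eqref{eq:bounded}, $|G_jF|\le\Lambda M$. Lemma \ref{lem:Duhamel} then gives, for $u\ge0$,
\begin{equation}\label{eq:onestep}
\nu_u(F)=\nu(Q_uF)+\frac12\sum_j\eps_j\int_0^u\nu_{u-s}\big(G_jQ_sF\big)\,ds .
\end{equation}
The map $w\mapsto S^j_wF(\mu)$ is holomorphic on $|w|<1/(2\Lambda)$, and its derivative at $0$ is $G_jF(\mu)$. Cauchy's formula yields the automatic differentiation rule
\begin{equation}\label{eq:autodiff}
G_jF=\frac1{2\pi}\int_0^{2\pi}\frac{S^j_{\rho e^{i\vartheta}}F}{\rho e^{i\vartheta}}\,d\vartheta,
\qquad0<\rho<\frac1{2\Lambda}.
\end{equation}

(b) Apply \eqref{eq:onestep} to $F=F_n$ and $u=t-T_n$. Then apply \eqref{eq:autodiff} to $Q_sF_n$, with $\rho=\theta^2/(16\ell_s(\Lambda_n))$. In view of \eqref{eq:scheme} and \eqref{eq:Psi}, the quantities
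\[
R_n:=\I_n\Big[\nu_{t-T_n}(F_n)\prod_{k=1}^n\Wc_k\Big]
\]
satisfy
\[
R_n=\I_n\Big[\nu\big(Q_{t-T_n}F_n\big)\prod_{k=1}^n\Wc_k\Big]+R_{n+1}.
\]
By Lemma \ref{lem:interp} and \eqref{eq:an}, all these integrals converge absolutely, and $|R_n|\le\kappa^n\Lambda_0^\theta\to0$. Summing over $n$ and using \eqref{eq:terms}, we obtain
\[
\E\big[e^{-X_t(f)}\big]=R_0=\E\big[\Psih\big].
\]

(c) The right-hand side depends on $X$ only through $\nu$. Laplace functionals determine laws on $\Mc$. Hence two solutions with the same initial law have the same one-dimensional marginals on $[0,T]$. Applying this to the solutions shifted by $T,2T,\dots$ extends it to all times. Well-posedness follows from Lemma \ref{lem:MP}(i) and (ii).
\end{proof}

\subsection{Proof of Theorem \ref{thm:local}}\label{sec:proof_local}

Fix an integer $q>8d/\alpha$. Let $\omega(y):=(1+|y|^2)^{q/2}$, with $\omega(\infty):=\infty$, and consider the closed sets
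\[
\Kc_n:=\{\mu\in\Mc:\ \mu(\omega)\le n\}.
\]

(i) \emph{A moment bound.} The functions $\omega_R:=\omega/(1+\omega/R)$, extended by $\omega_R(\infty)=R$, belong to $D(A)$. By concavity, $A\omega_R\le C_q\omega_R$, with $C_q$ independent of $R$. Let $X$ solve the martingale problem with any bounded rate, starting from $\mu_0$. Then $e^{-C_qt}X_t(\omega_R)$ is a non-negative supermartingale. The maximal inequality and monotone convergence give
\begin{equation}\label{eq:exit}
\P\big[X_s\notin\Kc_n\text{ for some }s\le t\big]\le e^{C_qt}\mu_0(\omega)/n .
\end{equation}
In particular, $X$ never charges $\infty$.

(ii) \emph{Approximation of the rate.} Fix $n$. We construct a rate $\gamma_n\le2\|g\|$ which satisfies Assumption \ref{ass:general} and equals $\gamma$ on $\Kc_n\times E$. The constants below may depend on $(n,q,d,r,h,g)$, but not on $j$. For $\mu\in\Kc_n$ and $x\in\R^d$,
\begin{equation}\label{eq:Hbounds}
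|H(\mu,x)|\le C(1+|x|)^{-q},\qquad|\partial_x^\beta H(\mu,x)|\le C\quad\text{for }|\beta|\le q .
\end{equation}
The first bound uses $(1+|x|)^q\le C(1+|x-y|)^q\omega(y)$.

For $j\ge0$, let $I_j$ consist of $\infty$ and of the points of $2^{-j}\Z^d\cap[-2^j,2^j]^d$. Thus $|I_j|\le C2^{2jd}$. For finite $\iota\in I_j$, let $\chi_{j,\iota}$ be the tensor product of hat functions of mesh $2^{-j}$ centred at $\iota$. Let $\chi_{j,\infty}$ be one minus their sum. This is a continuous partition of unity on $E$, and $\chi_{j,\infty}$ vanishes on $[-2^j,2^j]^d$.

For finite $\iota$, let $H_\iota(\mu,\cdot)$ be the Taylor polynomial of $H(\mu,\cdot)$ at $\iota$, of degree $q-1$. Put $H_\infty:=0$. By \eqref{eq:Hbounds},
\begin{equation}\label{eq:Taylor}
|H_\iota(\mu,x)-H(\mu,x)|\le C2^{-jq}\qquad\text{if }\mu\in\Kc_n\text{ and }\chi_{j,\iota}(x)>0 .
\end{equation}
Moreover, $H_\iota(\mu,x)$ is a linear function of the statistics $\int\partial^\beta h(\iota-y)\mu(dy)$, $|\beta|<q$. Their number $m_0$ depends only on $(q,d,r)$, and they are normalized after division by a constant. The coefficients of this linear function are bounded by $C$ on the support of $\chi_{j,\iota}$.

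Define
\[
\Gamma_j(\mu,x):=\sum_{\iota\in I_j}\chi_{j,\iota}(x)\,g\big(x,H_\iota(\mu,x)\big)\ \in[\inf g,\|g\|].
\]
By \eqref{eq:Taylor}, $\Gamma_j\to\gamma$ on $\Kc_n\times E$. Furthermore,
\[
\Gamma_{j+1}-\Gamma_j=\sum_{\iota\in I_{j+1},\ \iota'\in I_j}\chi_{j+1,\iota}\,\chi_{j,\iota'}\,\big[g(\cdot,H_\iota)-g(\cdot,H_{\iota'})\big].
\]
This sum has at most $C2^{4jd}$ terms. Each is a continuous function of $x$ and of $2m_0$ normalized statistics, with $[\,\cdot\,]_\alpha\le C$. By \eqref{eq:Taylor}, each is bounded by $C_12^{-jq\alpha}$ on $\Kc_n\times E$.

Truncate every term at $\pm C_12^{-jq\alpha}$, and let $D_j$ be the sum of the truncated terms. Then $D_j=\Gamma_{j+1}-\Gamma_j$ on $\Kc_n\times E$. By \eqref{eq:Holder}, the $\|\cdot\|_{\alpha/2}$ norms of the terms of $D_j$ add up to at most $C2^{j(4d-q\alpha/2)}$. This is summable in $j$, by the choice of $q$. Choose $j_0$ such that $\sum_{j\ge j_0}\|D_j\|\le\frac12\inf g$, and set
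\[
\gamma_n:=\Gamma_{j_0}+\sum_{j\ge j_0}D_j .
\]
Then $\frac12\inf g\le\gamma_n\le2\|g\|$, and $\gamma_n=\gamma$ on $\Kc_n\times E$. Also $\gamma_n$ has the form \eqref{eq:series} on all of $\Mc$, with $m=2m_0$ and exponent $\alpha/2$.

(iii) \emph{Conclusion.} By Theorem \ref{thm:general}, $\MP(\gamma_n)$ is well-posed. Let $\P^n$ be the law of its solution started at $\mu_0$. Consider either a solution of $\MP(\gamma)$ started at $\mu_0$, or one of the laws $\P^{n'}$ with $n'\ge n$. By Lemma \ref{lem:MP}(iv) and \eqref{eq:exit}, its distance to $\P^n$ in total variation on $[0,t]$ is at most $e^{C_qt}\mu_0(\omega)/n$. This proves uniqueness. It also shows that $\P^n$ converges, in total variation on each bounded time interval, to a law $\P^\infty$.

Let $F\in\Cc$, in the notation of the Appendix. The functions $\Ac_{\gamma_n}F$ are uniformly bounded, and coincide with $\Ac_\gamma F$ on $\Kc_n$. By \eqref{eq:exit}, the martingale property of $F(X_t)-\int_0^t\Ac_{\gamma_n}F(X_s)ds$ passes to the limit. Hence $\P^\infty$ solves $\MP(\gamma)$. \qed

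\appendix
\section{Appendix}

We first recall how the general theory of martingale problems applies to \eqref{eq:MP}. Let $\Cc$ be the set of functions
\[
F(\mu)=\Phi\big(\mu(1),\mu(f_1),\dots,\mu(f_k)\big),
\]
where $f_i\in D(A)$, and $\Phi$ is smooth and vanishes when its first argument is large. The space $\Mc$ is locally compact, and $\Cc$ is a dense subalgebra of $C_0(\Mc)$. Let $F'(\mu,x)$ and $F''(\mu,x)$ be the first two derivatives of $\eps\mapsto F(\mu+\eps\delta_x)$ at $0$, and set
\[
\Ac_\gamma F(\mu):=\mu\Big(AF'(\mu,\cdot)+\frac12\gamma(\mu,\cdot)F''(\mu,\cdot)\Big).
\]
By It\^o's formula, a solution of $\MP(\gamma)$ solves the martingale problem for $(\Ac_\gamma,\Cc)$. Conversely, take a c\`adl\`ag solution of the latter. The generator identifies the characteristics of the semimartingales $(X(1),X(f))$, and their jump measure is zero \cite[Theorem II.2.42]{JS}. So $X$ is continuous and solves $\MP(\gamma)$.

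\begin{Lemma}\label{lem:MP}
Let $\gamma\ge0$ be bounded and continuous.
\begin{itemize}
\item[\rm(i)] $\MP(\gamma)$ has a solution for every initial law.
\item[\rm(ii)] If any two solutions with the same initial law have the same one-dimensional marginals, then $\MP(\gamma)$ is well-posed.
\item[\rm(iii)] Suppose that each point of $\Mc$ has an open neighbourhood $O$ such that $\gamma$ coincides on $O\times E$ with a bounded continuous rate whose martingale problem is well-posed. Then $\MP(\gamma)$ is well-posed.
\item[\rm(iv)] Suppose that $\MP(\gamma)$ is well-posed. Let $X$ solve $\MP(\gamma')$, where the bounded Borel rate $\gamma'$ equals $\gamma$ on $\Kc\times E$ and $\Kc$ is closed. Then the law of $X$ on $[0,t]$ is within total variation distance $\P[X_s\notin\Kc\text{ for some }s\le t]$ of that of the solution of $\MP(\gamma)$ with the same initial law.
\end{itemize}
\end{Lemma}

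\begin{proof}
(i) We check the positive maximum principle. Let $F\in\Cc$ attain its maximum at $\mu$. Then $F'(\mu,\cdot)\le0$. Differentiating $\eps\mapsto F((1+\eps)\mu)$ gives $\mu(F'(\mu,\cdot))=0$. So $F'(\mu,\cdot)$ vanishes on the support of $\mu$. On this support, we thus have $AF'(\mu,\cdot)\le0$ and $F''(\mu,\cdot)\le0$. Hence $\Ac_\gamma F(\mu)\le0$.

By \cite[Theorem 4.5.4]{EK}, there is a c\`adl\`ag solution in the one-point compactification of $\Mc$. Let $\Phi$ be a smooth cut-off function equal to one on $[0,1]$. The functions $\Phi(\mu(1)/n)$ tend boundedly to one, and their images under $\Ac_\gamma$ are $O(1/n)$. By \cite[Theorem 4.3.8]{EK}, the solution stays in $\Mc$.

(ii) This is \cite[Theorem 4.4.2]{EK}, together with (i).

(iii) By \cite[Theorem 4.6.1]{EK}, the problem stopped on leaving each such $O$ has a unique solution. Countably many of these sets cover $\Mc$, and existence holds by (i). The claim is then \cite[Theorem 4.6.2]{EK}.

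(iv) The law of the solution of $\MP(\gamma)$ is a Borel function of its starting point \cite[Theorem 4.4.6]{EK}. Let $S$ be the minimum of $t$ and the exit time of $X$ from $\Kc$. Continue $X$ after $S$ by a conditionally independent solution of $\MP(\gamma)$ started at $X_S$. The resulting process solves $\MP(\gamma)$, and agrees with $X$ on $[0,S]$.
\end{proof}

We next expand a H\"older function of finitely many statistics into switches.

\begin{Lemma}\label{lem:Fejer}
Let $a\in(0,1)$, $m,n\ge1$ and $\theta:=a/(8m+16)$. There is a constant $C=C(a,m,n)$ with the following property. For every continuous $g:E\times\R^m\to\R$ with $\|g\|_a<\infty$, and every normalized $h\in C(E)^m$, there are reals $\eps_l$ and switches $b_l$ of complexity $K_l$ such that
\[
g\big(x,\mu(h)\big)=\sum_l\eps_l\,b_l(\mu,x)\quad\text{if }\mu(1)\le n,
\qquad
\sum_l|\eps_l|K_l^{2\theta}\le C\|g\|_a .
\]
\end{Lemma}

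\begin{proof}
We may assume that $g\ne0$.

(i) Let $\varpi(v):=\arcsin(\sin v)$. This function is $2\pi$-periodic, $1$-Lipschitz, and equal to $v$ on $[-1,1]$. Set $m':=m+1$, $\tilde h:=(1,h)/n$, and
\[
\tilde g(x,v_0,\dots,v_m):=e^{n\varpi(v_0)}\,g\big(x,n\varpi(v_1),\dots,n\varpi(v_m)\big).
\]
If $\mu(1)\le n$, then $g(x,\mu(h))=e^{-\mu(1)}\tilde g(x,\mu(\tilde h))$. We regard $\tilde g(x,\cdot)$ as a function on the torus $(\R/2\pi\Z)^{m'}$, whose distance is denoted by $|v-v'|$. Its norm $B:=\|\tilde g\|_a$ for this distance satisfies $B\le C\|g\|_a$.

(ii) For $L=2^l$, consider the normalized Fej\'er kernel
\[
\varphi_L(u):=\frac1L\sum_{|k|<L}\Big(1-\frac{|k|}L\Big)e^{iku}=\Big(\frac{\sin(Lu/2)}{L\sin(u/2)}\Big)^2 .
\]
For $y$ in the grid of mesh $2\pi/L$ on the torus, let $\rho_{L,y}(v):=\prod_{k=0}^m\varphi_L(v_k-y_k)$. These functions are non-negative, and $\sum_y\rho_{L,y}=1$. Each is a trigonometric polynomial of degree less than $L$ in every variable, whose coefficients have moduli adding up to one. We have $\varphi_L(u)\le1\wedge(\pi/Lu)^2$ for $|u|\le\pi$. As $a<1$, this gives
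\begin{equation}\label{eq:Fejer}
\sum_y\rho_{L,y}(v)\,|v-y|^a\le CL^{-a}.
\end{equation}
Hence $\tilde g_L(x,v):=\sum_y\rho_{L,y}(v)\tilde g(x,y)$ converges uniformly to $\tilde g$. Moreover $\tilde g_1(x,v)=\tilde g(x,0)$ and, for $L\ge2$,
\[
\tilde g_L(x,v)-\tilde g_{L/2}(x,v)=\sum_{y\ne y'}\rho_{L,y}(v)\,\rho_{L/2,y'}(v)\,\big(\tilde g(x,y)-\tilde g(x,y')\big).
\]

(iii) By \eqref{eq:Fejer}, there is $C_1\ge1$ such that
\[
\sum_{y,y'}\rho_{L,y}(v)\rho_{L/2,y'}(v)\,|y-y'|^a\le C_1L^{-a}.
\]
For $y\ne y'$, define
\begin{align*}
p_{y,y'}(\mu)&:=\frac{L^a|y-y'|^a}{C_1}\;e^{-\mu(1)}\,\big(\rho_{L,y}\,\rho_{L/2,y'}\big)\big(\mu(\tilde h)\big),\\
\phi^\pm_{y,y'}(x)&:=\frac{\big(\tilde g(x,y)-\tilde g(x,y')\big)^\pm}{B\,|y-y'|^a},
\end{align*}
and $b_L^\pm:=\sum_{y\ne y'}p_{y,y'}\phi^\pm_{y,y'}$. Then $p_{y,y'}\ge0$, $\sum p_{y,y'}\le1$, and $0\le\phi^\pm_{y,y'}\le1$.

Each $p_{y,y'}$ is an exponential sum. Its exponents have the form $1-ik\cdot\tilde h$ with $|k|_\infty\le2L$, and so belong to $\Dc_{1+4m'^2L^2}$. The moduli of all the coefficients, over all pairs $(y,y')$, add up to at most $CL^{2m'+1}$. Thus $b_L^\pm$ are switches of complexity $CL^{2m+4}$, and
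\[
e^{-\mu(1)}\big(\tilde g_L-\tilde g_{L/2}\big)\big(x,\mu(\tilde h)\big)=C_1BL^{-a}\big(b_L^+-b_L^-\big)(\mu,x).
\]
Similarly, $e^{-\mu(1)}\tilde g(x,0)=B(b_1^+-b_1^-)$, where $b_1^\pm:=e^{-\mu(1)}\tilde g(x,0)^\pm/B$ are switches of complexity one. Summing over $L=2^l$ gives the expansion. The bound follows from $L^{-a}(L^{2m+4})^{2\theta}=L^{-a/2}$.
\end{proof}

\end{document}
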